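\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pb}{p^{\mathrm b}}
\newcommand{\Rseq}{R^{\mathrm{seq}}}

\title{How Much Can One Improve on a Lottery?\\ Efficient Experiments with Many Treatments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assignment rules are usually estimated from an experiment run as a lottery. We find the smallest worst-case regret attainable when the experiment and the rule are chosen together. There are $K$ treatments and $n$ subjects, and both $K$ and $n/K$ grow. In units of $\sigma\sqrt{K/n}$, where $\sigma$ is the outcome scale, a balanced trial has regret $\sqrt{2\log K}$ to first order. The best nonadaptive trial has regret $\sqrt{(2/3)\log K}$, and it gives the treatments unequal, random sample sizes. Each further wave replaces the logarithm by its logarithm. The best sequential experiment has regret $e^{-1/2}$. We also obtain the exact sequential bound under a weak Kullback--Leibler penalty for departing from a benchmark lottery, and show that adaptation brings no first-order gain under a strong penalty. Every bound is attained by an explicit design.
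\end{abstract}

\section{Introduction}

A planner who must choose among training programs, savings products or outreach messages often begins by assigning them at random. She then uses the results to select a rule for the rest of the population. The welfare of that rule depends on two choices: how the subjects were assigned, and how their outcomes were turned into a rule.

Fang, Ridder, and Xie (2025) study the second choice. Their planner maximizes mean outcomes less a Kullback--Leibler penalty for moving away from a benchmark lottery. For a given design, a fixed positive penalty and a class of rules of fixed dimension, they derive the efficiency bound for regret and identify estimators that attain it. They cite adaptive experiments as a motivation, but leave adaptively collected data and growing classes outside their theory. Without the penalty they compare upper bounds on regret.

This paper asks for the efficiency bound when the design can be chosen too. With two treatments the answer is known: the Neyman allocation is minimax, so adaptation adds nothing once the variances are known (Adusumilli, 2022). With many treatments the order of minimax regret is known. To our knowledge its asymptotic value is not, and no design has been shown to be efficient. We solve the problem as the number of treatments $K$ grows. Table~\ref{tab:main} gives the results without a penalty, expressed as sample sizes.

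\begin{table}[h]
\centering
\begin{tabular}{lc}
\toprule
Design & Subjects needed, in units of $\sigma^2K/\varepsilon^2$\\
\midrule
One wave, fixed allocation & $2\log K$\\
One wave, best randomized allocation & $\frac23\log K$\\
Two waves & $\frac23\log\log K$\\
$r$ waves & $\frac23\log\cdots\log K$ \ ($r$ logarithms)\\
Sequential & $1/e$\\
\bottomrule
\end{tabular}
\caption{First-order sample size for worst-case expected regret $\varepsilon$}
\label{tab:main}
\end{table}

We make three contributions. First, we determine the minimax regret over all sequential experiments. It is asymptotic to $e^{-1/2}\sigma\sqrt{K/n}$, both for Gaussian outcomes and for arbitrary bounded outcomes. The efficient design adds a constant to each treatment's total outcome, samples the treatment with the highest resulting average, and ends with a short runoff. It needs no knowledge of the baseline outcome or of the effect sizes. The same search gives the exact sample size for selecting a near-best treatment at any fixed confidence level.

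Second, we determine the minimax regret for every fixed number of waves. The answer is unexpected even for one wave. The problem is symmetric in the treatments, yet the balanced trial needs three times as many subjects as the best nonadaptive trial. The latter draws the sample size of each treatment in proportion to the square of an independent uniform variable.

Third, we show how the benchmark penalty changes the value of experimental design. Under a weak penalty the sequential bound has a closed form, and a balanced trial misses it by a factor of order $\sqrt{\log K}$. Under a strong penalty the balanced trial is efficient among all sequential experiments.

\paragraph{Related literature.}
The regret criterion follows Manski (2004), Stoye (2009), and Hirano and Porter (2009). Kitagawa and Tetenov (2018) and Athey and Wager (2021) bound regret for a given design. Yang and Yuan (2026) determine its order for a general feasible set under a given Gaussian sampling scheme. Manski and Tetenov (2016) use regret to choose the size of a multi-arm trial. Kasy and Sautmann (2021) propose adaptive designs for policy choice, and Imbens, Qin, and Wager (2025) show that adaptation can dominate a balanced trial in large-deviation terms. Kiefer (1958) observed, in a testing problem, that randomizing over asymmetric designs can beat a symmetric one.

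In the bandit literature our unpenalized criterion is called simple regret. Its minimax order is $\sqrt{K/n}$ (Audibert and Bubeck, 2009; Bubeck, Munos, and Stoltz, 2011). Even-Dar, Mannor, and Mansour (2006) and Mannor and Tsitsiklis (2004) give the order of the sample size for near-best selection. The closest sharp result is that of Hassidim, Kupfer, and Singer (2020). For bounded outcomes and small error probabilities they approach the constant in our Theorem~\ref{thm:select}, and they prove it optimal among elimination algorithms. We cover every fixed error probability and all designs. The efficiency bound for expected regret depends on error probabilities that are not small. Agarwal, Agarwal, Assadi, and Khanna (2017) found the iterated-logarithm tradeoff between waves and sample size, up to constants, for identification with a known gap.

Several tools are borrowed. Our sequential lower bound is the standard change of measure of Auer, Cesa-Bianchi, Freund, and Schapire (2002), in the form given by Garivier, M\'enard, and Stoltz (2019). What is new is that it is attained. Sequential search for one good alternative with known means goes back to Posner and Rumsey (1966). Bonuses inversely proportional to the sample size appear in Simchi-Levi, Zheng, and Zhu (2022). Li, Fan, and Hong (2025) analyze greedy selection through the lowest value reached by the best treatment's running average, an idea we also use.

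\paragraph{Organization of the paper.}
Section~\ref{sec:model} sets up the problem. Section~\ref{sec:bounds} states the efficiency bounds, and Section~\ref{sec:designs} constructs the designs that attain them. Section~\ref{sec:select} treats selection with a prescribed confidence. Section~\ref{sec:conclusion} concludes. Proofs are in the Appendix.

\section{Model and Design Criterion}\label{sec:model}

Treatment $k\in\{1,\dots,K\}$ has outcome distribution $F_k$ with mean $\mu_k$. The $t$th subject assigned to treatment $k$ has outcome $Y_{k,t}\sim F_k$, and all these outcomes are independent. Write $\mu_{(1)}\ge\dots\ge\mu_{(K)}$ for the ordered means and $\mu^*=\mu_{(1)}$.

\begin{assumption}\label{ass:model}
One of the following models is maintained.
(i) Gaussian: $F_k=\mathcal N(\mu_k,\sigma^2)$, with $\sigma$ known and $\mu\in\mathbb R^K$ unrestricted.
(ii) Bounded: each $F_k$ is an arbitrary distribution on $[0,1]$, and $\sigma=1/2$.
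\end{assumption}

In both models
\begin{equation}\label{eq:subg}
\E\exp\{\eta(Y_{k,t}-\mu_k)\}\le\exp(\eta^2\sigma^2/2)\qquad\text{for all }\eta\in\mathbb R.
\end{equation}
Our upper bounds use only \eqref{eq:subg}.

An assignment rule is a probability vector $p$ on the treatments. Let $\pb$ be the uniform lottery. For $\lambda\ge0$ we use the criterion of Fang, Ridder, and Xie (2025),
\[
W(p)=p\cdot\mu-\lambda\,\KL(p\,\|\,\pb).
\]
Its maximum is $V(\mu)=\lambda\log(K^{-1}\sum_ke^{\mu_k/\lambda})$ if $\lambda>0$, and $V(\mu)=\mu^*$ if $\lambda=0$.

\subsection{Designs and regret}

A \emph{sequential design} assigns at most $n$ subjects one at a time and then reports a rule $\hat p$. Each decision may use all earlier outcomes and external randomization. An \emph{$r$-wave design} assigns the subjects in at most $r$ batches. The size and the assignments of a batch are chosen before any of its outcomes are seen. The first wave is \emph{fixed} if its treatment counts are nonrandom, or if a nonrandom number of subjects are assigned independently with nonrandom probabilities.

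The minimax regret of a class of designs is
\[
\inf_{\text{design}}\ \sup_{F_1,\dots,F_K}\ \big\{V(\mu)-\E W(\hat p)\big\}.
\]
We denote it by $\Rseq$ for sequential designs, by $R^{(r)}$ for $r$-wave designs, and by $R^{(r)}_{\mathrm{fix}}$ for $r$-wave designs with a fixed first wave.

\subsection{The scale of the problem}

The natural unit of regret is the standard error of a treatment mean in a balanced trial,
\[
s=\sigma\sqrt{K/n}.
\]

\begin{assumption}\label{ass:limit}
$K\to\infty$ and $n/K\to\infty$. The weight $\lambda$ may vary with $K$ and $n$.
\end{assumption}

Assigning everyone to a single treatment incurs the penalty $\lambda\log K$. We call the penalty \emph{weak} if $\lambda\log K=O(s)$, which includes $\lambda=0$, and \emph{strong} if $\lambda/s\to\infty$. We write $x\sim y$ when $x/y\to1$. Iterated logarithms are denoted by $L_0=K$ and $L_r=\log L_{r-1}$.

\section{Efficiency Bounds for Penalized-Welfare Regret}\label{sec:bounds}

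The first theorem gives the efficiency bound over all experiments.

\begin{theorem}\label{thm:seq}
Let Assumptions~\ref{ass:model} and~\ref{ass:limit} hold, and suppose that $\lambda\log K/s\to\ell\in[0,\infty)$. Then
\[
\frac{\Rseq}{s}\to c(\ell):=\max_{z>0}\,(z-\ell)e^{-z^2/2}=\frac{e^{-z_\ell^2/2}}{z_\ell},
\qquad z_\ell=\frac{\ell+\sqrt{\ell^2+4}}{2}.
\]
In particular, without a penalty, $\Rseq\sim e^{-1/2}\sigma\sqrt{K/n}$.
\end{theorem}

The formula describes a search. Suppose one treatment exceeds all the others by $zs$. Every experiment misses it with probability at least $e^{-z^2/2}-o(1)$, averaged over its label, and a miss costs about $(z-\ell)s$. The theorem says that no other configuration of means is harder, and that a single design handles all configurations at once.

The next theorem covers experiments that can be revised only a few times.

\begin{theorem}\label{thm:waves}
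Let Assumptions~\ref{ass:model} and~\ref{ass:limit} hold. Fix $r\ge1$, and suppose that $\lambda\log K=O(s)$ and $n/(KL_r)\to\infty$. Then
\[
R^{(r)}\sim s\sqrt{\tfrac23L_r},
\qquad
R^{(r)}_{\mathrm{fix}}\sim s\sqrt{2L_r}.
\]
\end{theorem}

For $r=1$ the second bound is attained by the balanced trial followed by the empirical success rule. No lottery with fixed probabilities does better to first order.

\begin{remark}[Why balance is inefficient]
In one wave, a lone good treatment stands out when its advantage exceeds about $\sqrt{2\log K}$ of its own standard errors. In a balanced trial this threshold is the same for all treatments, so an advantage just below it is almost always missed. Random sample sizes make the threshold random. Small advantages are then sometimes found, and large ones are only occasionally missed. The efficient design equalizes expected regret over all advantages above a cutoff. As with any randomized design, the guarantee averages over the randomization.
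\end{remark}

These gains disappear when the planner places enough weight on the benchmark.

\begin{theorem}\label{thm:strong}
Let Assumptions~\ref{ass:model} and~\ref{ass:limit} hold, and suppose that $\lambda/s\to\infty$. Then
\[
\Rseq\sim R^{(1)}_{\mathrm{fix}}\sim\frac{s^2}{2\lambda}.
\]
The bound is attained by the balanced trial with $\hat p_k\propto\exp(\bar Y_k/\lambda)$, where $\bar Y_k$ is the sample mean for treatment $k$.
\end{theorem}

To first order in $K$, this is the efficient mean regret of Fang, Ridder, and Xie (2025) for a balanced trial with equal means. Theorem~\ref{thm:strong} shows that in their regime the worst case cannot be improved by redesigning the experiment.

\begin{remark}[Covariates]
Suppose there is a fixed number of covariate strata, with population weights $w_x$ and $n_x$ subjects, and each stratum receives its own rule. If each stratum satisfies the hypotheses, the bounds for $\Rseq$ and $R^{(r)}$ become the $w_x$-weighted sums of the stratum bounds. For the upper bound, run the designs separately. Each lower bound is proved under a prior that does not depend on the design. With independent priors across strata, the data from other strata are external randomization.
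\end{remark}

\section{Efficient Designs and Regret}\label{sec:designs}

\subsection{Search with a bonus and a cap}

The sequential design is built from one procedure. Its inputs are a set $A$ of $K'$ treatments, a bonus $a>0$, a number of steps $N$, and an integer cap $h$ with $K'h\ge N$.

\medskip\noindent
\textbf{Search$(A,a,N,h)$.} Assign one subject to each treatment in $A$. Then take $N$ steps. At each step, call a treatment eligible if it has been chosen in fewer than $h$ earlier steps. Assign one subject to the eligible treatment with the largest index
\[
\frac{a+\text{sum of its outcomes}}{\text{number of its outcomes}},
\]
breaking ties by the smallest label. Return the rule $p$, where $p_k$ is the fraction of the $N$ steps at which $k$ was chosen.
\medskip

Define the error term
\[
\epsilon(K',N)=\frac{\sigma}{N}\Big\{(N+K')^{1/2}+2K'^{3/4}(N+K')^{1/4}\Big\}.
\]
Under Assumption~\ref{ass:limit}, $\epsilon(K',N)=o(s)$ uniformly in $K'\le K$ whenever $N$ is of order $n$.

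\begin{lemma}\label{lem:search}
Let \eqref{eq:subg} hold, and let $\theta$ be the smallest index of a chosen treatment over the $N$ steps.
\begin{enumerate}
\item[(i)] $p\cdot\mu\ge\theta-K'a/N-\Xi$, where $\Xi\ge0$ and $\E\Xi\le\epsilon(K',N)$.
\item[(ii)] If $1\le m\le j\le K'$ and $mh\ge N$, and $\mu_{(j)}$ is the $j$th largest mean in $A$, then
\[
\E[p\cdot\mu]\ge\mu_{(j)}-\frac{\sigma^2m}{2a(j-m+1)}-\frac{K'a}{N}-\epsilon(K',N).
\]
\end{enumerate}
\end{lemma}

The next lemma is the source of the sharp constant. The same random variable controls both the cost of missing the best treatment and the probability of missing it.

\begin{lemma}\label{lem:miss}
Let \eqref{eq:subg} hold. Run the search on all $K$ treatments with $h<N\le(K-1)h$, and put $N'=N-h$. Let $\mathcal S$ be the set of treatments chosen $h$ times, and let $p^0$ be the shares of the first $N'$ steps. Fix a treatment $k^*$ with mean $\mu^*$. There are random variables $X$ and $\Xi\ge0$, determined by the outcomes $\mathcal Y=(Y_{k,t})_{k\ne k^*,\,t\ge1}$, such that $\E\Xi\le\epsilon(K,N')$,
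\[
\mu^*-p^0\cdot\mu\le X+\Xi,
\qquad
\Prb(k^*\notin\mathcal S\mid\mathcal Y)\le\exp\Big\{-\frac{2a}{\sigma^2}\Big(X-\frac{Ka}{N'}\Big)\Big\}.
\]
\end{lemma}

\subsection{The efficient sequential design}\label{sec:seqdesign}

Fix an integer $q\ge10$ and put $\delta=1/q$. The design has four stages. Each search uses new subjects.
\begin{enumerate}
\item \emph{Main search.} Search all treatments with $a=\sigma^2z_\ell/(2s)$, $N=\lfloor(1-4\delta)n\rfloor$ and $h=\lceil\delta^{-3}n/K\rceil$. Record $\mathcal S$ and $p^0$ as in Lemma~\ref{lem:miss}.
\item \emph{Runoff.} Search $\mathcal S$ with $a=\sigma^2/(\delta s)$ and $N=h=\lfloor\delta n\rfloor$. Call the result $p^{\mathcal S}$. If $\mathcal S$ is empty, set $p^{\mathcal S}=p^0$.
\item \emph{Broad searches.} For $i=1,\dots,q-1$, put $j_i=\lceil K^{i\delta}\rceil$ and $m_i=\lfloor\delta^4j_i\rfloor$. Search all treatments with $a=\delta^3\sigma^2/s$, $N=\lfloor\delta^2n\rfloor$ and $h=\lceil N/m_i\rceil$. Call the result $p^i$.
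\item \emph{Comparison.} For each of the $q+1$ candidates $p$, assign $\lceil p_k\lfloor\delta^2n/2\rfloor\rceil$ new subjects to treatment $k$, and estimate $W(p)$ from their sample means. Report the candidate with the largest estimate.
\end{enumerate}
The stages use at most $(1-\delta)n+O(qK)$ subjects, so the design is feasible for large $n$. Stage~3 looks for groups of good treatments, over which a rule can spread at a smaller penalty. It is not needed when $\lambda=0$. The proof of Theorem~\ref{thm:seq} shows that the limiting worst-case regret, divided by $s$, tends to $c(\ell)$ as $\delta\to0$.

\subsection{The efficient design with $r$ waves}

Fix $\delta\in(0,1/10]$ and draw $U_1,\dots,U_K$ independently and uniformly from $[0,1]$. In the first wave, give treatment $k$
\begin{equation}\label{eq:alloc}
n_k=\Big\lceil\frac nK\big\{3(1-4\delta)U_k^2+\delta\big\}\Big\rceil
\end{equation}
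subjects. Compute the lower confidence bounds $B_k=\bar Y_k-\sigma\sqrt{2L_r/n_k}$. Keep the $m=\lceil K/L_{r-1}\rceil$ treatments with the largest $B_k$, breaking ties by label. If $r=1$, then $m=1$ and this is the selected treatment. Otherwise apply an $(r-1)$-wave design with $\lfloor\delta n\rfloor$ new subjects to the treatments kept. In the exponentially unlikely event that $\sum_kn_k>(1-\delta)n$, run a balanced trial instead.

\begin{lemma}\label{lem:screen}
Let \eqref{eq:subg} hold, and suppose that $L_r>0$ and $m<K$. With the allocation \eqref{eq:alloc}, ignoring the budget, the set $\mathcal S$ of treatments kept satisfies
\[
\E\Big[\mu^*-\max_{k\in\mathcal S}\mu_k\Big]\le\frac{s}{1-\delta}\sqrt{\frac{2L_r}{3(1-4\delta)}}+3\delta^{-3/2}s.
\]
If every $U_k$ is replaced by the constant $3^{-1/2}$, the bound holds with the $3$ under the square root replaced by $1$.
\end{lemma}

\section{Selection Guarantees in the Unpenalized Case}\label{sec:select}

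A planner may prefer a guarantee on the probability of a poor choice. Let $\hat k$ be the single treatment that a design selects.

\begin{theorem}\label{thm:select}
Under Assumptions~\ref{ass:model} and~\ref{ass:limit}, for every fixed $z>0$,
\[
\inf_{\text{sequential designs}}\ \sup_{F_1,\dots,F_K}\ \Prb(\mu^*-\mu_{\hat k}>zs)\to e^{-z^2/2}.
\]
\end{theorem}

Equivalently, fix any $\alpha\in(0,1)$. As $K\to\infty$ and $\varepsilon/\sigma\to0$, selecting a treatment within $\varepsilon$ of the best with probability $1-\alpha$ requires
\[
n\sim2\sigma^2K\log(1/\alpha)/\varepsilon^2
\]
subjects, and this many suffice.

\section{Conclusion}\label{sec:conclusion}

With many treatments and a weak penalty, a balanced trial needs three times as many subjects as the best nonadaptive experiment. Without a penalty it needs $2e\log K$ times as many as the best sequential one. With a strong penalty it is already efficient. In each case the bound applies to the experiment and the estimator together, and it is attained.

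The results are first-order limits in $K$, and the iterated logarithms in Theorem~\ref{thm:waves} grow slowly. We do not claim that the ratios are accurate for a handful of treatments. The exact sequential value for a fixed $K\ge3$ remains open here, as do penalties between the weak and strong regimes and constrained classes of covariate-based rules.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
Adusumilli, K. (2022). Neyman allocation is minimax optimal for best arm identification with two arms. arXiv:2204.05527.

Agarwal, A., S. Agarwal, S. Assadi, and S. Khanna (2017). Learning with limited rounds of adaptivity: Coin tossing, multi-armed bandits, and ranking from pairwise comparisons. \emph{COLT}.

Athey, S. and S. Wager (2021). Policy learning with observational data. \emph{Econometrica} 89.

Audibert, J.-Y. and S. Bubeck (2009). Minimax policies for adversarial and stochastic bandits. \emph{COLT}.

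Auer, P., N. Cesa-Bianchi, Y. Freund, and R. Schapire (2002). The nonstochastic multiarmed bandit problem. \emph{SIAM Journal on Computing} 32.

Bubeck, S., R. Munos, and G. Stoltz (2011). Pure exploration in finitely-armed and continuous-armed bandits. \emph{Theoretical Computer Science} 412.

Even-Dar, E., S. Mannor, and Y. Mansour (2006). Action elimination and stopping conditions for the multi-armed bandit and reinforcement learning problems. \emph{JMLR} 7.

Fang, Y., G. Ridder, and H. Xie (2025). Improving on a lottery: Efficient estimation of optimal assignment rules. arXiv:2512.19230.

Garivier, A., P. M\'enard, and G. Stoltz (2019). Explore first, exploit next: The true shape of regret in bandit problems. \emph{Mathematics of Operations Research} 44.

Gill, R. and B. Levit (1995). Applications of the van Trees inequality: A Bayesian Cram\'er--Rao bound. \emph{Bernoulli} 1.

Hassidim, A., R. Kupfer, and Y. Singer (2020). An optimal elimination algorithm for learning a best arm. \emph{NeurIPS}.

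Hirano, K. and J. Porter (2009). Asymptotics for statistical treatment rules. \emph{Econometrica} 77.

Imbens, G., C. Qin, and S. Wager (2025). Admissibility of completely randomized trials: A large-deviation approach. Preprint.

Kasy, M. and A. Sautmann (2021). Adaptive treatment assignment in experiments for policy choice. \emph{Econometrica} 89.

Kiefer, J. (1958). On the nonrandomized optimality and randomized nonoptimality of symmetrical designs. \emph{Annals of Mathematical Statistics} 29.

Kitagawa, T. and A. Tetenov (2018). Who should be treated? Empirical welfare maximization methods for treatment choice. \emph{Econometrica} 86.

Li, Z., W. Fan, and L. J. Hong (2025). The (surprising) sample optimality of greedy procedures for large-scale ranking and selection. \emph{Management Science} 71.

Mannor, S. and J. Tsitsiklis (2004). The sample complexity of exploration in the multi-armed bandit problem. \emph{JMLR} 5.

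Manski, C. (2004). Statistical treatment rules for heterogeneous populations. \emph{Econometrica} 72.

Manski, C. and A. Tetenov (2016). Sufficient trial size to inform clinical practice. \emph{PNAS} 113.

Posner, E. and H. Rumsey (1966). Continuous sequential decision in the presence of a finite number of hypotheses. \emph{IEEE Transactions on Information Theory} 12.

Simchi-Levi, D., Z. Zheng, and F. Zhu (2022). A simple and optimal policy design for online learning with safety against heavy-tailed risk. \emph{NeurIPS}.

Stoye, J. (2009). Minimax regret treatment choice with finite samples. \emph{Journal of Econometrics} 151.

Yang, H. and M. Yuan (2026). Geometry, local minimax risk, and the limits of sample average approximation in linear stochastic optimization. arXiv:2611.25007.
\endgroup

\appendix
\begin{center}{\large\bf APPENDIX}\end{center}

\section{Proofs of lemmas and theorems in the main text}

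All $o(\cdot)$ and $O(\cdot)$ terms are uniform over outcome distributions and, in the lower bounds, over designs. They may depend on $\delta$, $r$, $z$ and $\ell$, which are held fixed. Facts (B1)--(B4) are listed in Appendix~\ref{app:aux}.

Write $\xi_{k,t}=Y_{k,t}-\mu_k$ and $M_{k,t}=\sum_{i\le t}\xi_{k,i}$, with $M_{k,0}=0$. For a search with bonus $a$, define
\[
Z_k=\sup_{t\ge1}\frac{-M_{k,t}-a}{t}.
\]
The index of treatment $k$ is always at least $\mu_k-Z_k$, and the $Z_k$ are independent. Moreover,
\begin{equation}\label{eq:Z}
\Prb(Z_k\ge y)\le\exp(-2ay/\sigma^2)\qquad\text{for all }y\in\mathbb R.
\end{equation}
This is trivial for $y\le0$. For $y>0$, put $\eta=2y/\sigma^2$. By \eqref{eq:subg}, $\exp(-\eta M_{k,t}-\eta^2\sigma^2t/2)$ is a nonnegative supermartingale that starts at one. If $Z_k>y$, it exceeds $e^{\eta a}$ for some $t$. So (B2) gives $\Prb(Z_k>y)\le e^{-\eta a}$, and \eqref{eq:Z} follows by letting $y'\uparrow y$.

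\begin{proof}[Proof of Lemma~\ref{lem:search}]
(i) Let $t_k=Np_k$. If $t_k\ge1$, treatment $k$ had exactly $t_k$ outcomes when it was last chosen, and its index was then at least $\theta$. Hence
\[
\theta t_k\le t_k\mu_k+M_{k,t_k}+a.
\]
This also holds when $t_k=0$. Summing over $k\in A$ gives the claim with $\Xi=N^{-1}|\sum_kM_{k,t_k}|$. To bound $\E\Xi$, write
\[
\sum_kM_{k,t_k}=\sum_kM_{k,t_k+1}-\sum_k\xi_{k,t_k+1}.
\]
The first sum on the right adds all $N+K'$ observed errors. In the order of observation they are martingale differences, with conditional second moments at most $\sigma^2$ and fourth moments at most $16\sigma^4$ by (B1). So this sum has mean absolute value at most $\sigma(N+K')^{1/2}$. The second sum adds $K'$ of the observed errors. By H\"older's inequality its absolute value is at most $K'^{3/4}$ times the fourth root of the sum of the fourth powers of all observed errors. Its mean absolute value is therefore at most $2\sigma K'^{3/4}(N+K')^{1/4}$.

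(ii) Among the $j$ best treatments, take the $m$ with the smallest values of $Z_k^+=\max(Z_k,0)$. Let $Z^+_{(m)}$ be the largest of those $m$ values. Since $mh\ge N$, at least one of the $m$ treatments is eligible at every step. Thus $\theta\ge\mu_{(j)}-Z^+_{(m)}$. By \eqref{eq:Z}, the $Z_k^+$ are stochastically dominated by independent exponential variables with mean $\sigma^2/(2a)$. The formula for the mean of an exponential order statistic gives
\[
\E Z^+_{(m)}\le\frac{\sigma^2}{2a}\sum_{i=0}^{m-1}\frac1{j-i}\le\frac{\sigma^2m}{2a(j-m+1)}.
\]
Combine this with (i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:miss}]
Consider the reduced search, which omits $k^*$ and uses the same outcomes $\mathcal Y$. Whenever the full search chooses a treatment other than $k^*$, it chooses the eligible one with the largest index among the others. By induction, its choices other than $k^*$ form an initial segment of the choices of the reduced search, with the same indices.

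Let $p'$, $\theta'$ and $\Xi$ be the quantities of Lemma~\ref{lem:search} for the reduced search with $N'$ steps. Put $X=\mu^*-\theta'+Ka/N'$. All of these are functions of $\mathcal Y$. The initial-segment property gives $p^0_k\le p'_k$ for $k\ne k^*$. Therefore
\[
\mu^*-p^0\cdot\mu=\sum_{k\ne k^*}p_k^0(\mu^*-\mu_k)\le\mu^*-p'\cdot\mu\le X+\Xi.
\]

Suppose that $k^*\notin\mathcal S$. Then $k^*$ is eligible at every step, so every chosen index is at least $\mu^*-Z_{k^*}$. Also, the other treatments are chosen more than $N'$ times, so the full search makes all $N'$ choices of the reduced search. Hence $\theta'\ge\mu^*-Z_{k^*}$, that is, $Z_{k^*}\ge X-Ka/N'$. Since $Z_{k^*}$ is independent of $\mathcal Y$, \eqref{eq:Z} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:screen}]
Fix a best treatment $k^*$. Let $C$ be the $m$th largest $B_k$ among the other treatments. Let $D$ be the largest mean among the $m$ other treatments that rank highest. If $k^*$ is dropped, then $B_{k^*}\le C$ and these $m$ treatments are kept. Hence
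\begin{equation}\label{eq:split}
\mu^*-\max_{k\in\mathcal S}\mu_k\le(\mu^*-C)_+\mathbf 1\{B_{k^*}\le C\}+(C-D)_+.
\end{equation}

If $C-D>y\ge0$, at least $m$ treatments have $B_k-\mu_k>y$. Since $n_k\ge\delta n/K$, (B1) gives
\[
\Prb(B_k-\mu_k>y)\le e^{-L_r}\exp\{-\delta y^2/(2s^2)\}.
\]
Now $K/m\le e^{L_r}$, so Markov's inequality yields $\Prb(C-D>y)\le\exp\{-\delta y^2/(2s^2)\}$. Thus $\E(C-D)_+\le2s\delta^{-1/2}$.

For the first term of \eqref{eq:split}, put $w=\sigma\sqrt{2L_r/n_{k^*}}$ and $\zeta=|\bar Y_{k^*}-\mu^*|$. Both are independent of $C$, so the term has mean at most $\sup_{x>0}x\,\Prb(w+\zeta\ge x)$. By \eqref{eq:alloc}, $w\le\bar w/U_{k^*}$ with $\bar w=s\sqrt{2L_r/\{3(1-4\delta)\}}$. Hence $\Prb(w\ge x)\le\bar w/x$. Also $\E\zeta\le s\delta^{-1/2}$. It follows that
\[
x\,\Prb(w+\zeta\ge x)\le x\,\Prb\{w\ge(1-\delta)x\}+x\,\Prb(\zeta\ge\delta x)\le\frac{\bar w}{1-\delta}+\delta^{-3/2}s.
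\]
If $U_k=3^{-1/2}$, then $w\le\sqrt3\,\bar w$, and the same argument applies with $\sqrt3\,\bar w$ in place of $\bar w$.
\end{proof}

\paragraph{Distributions used in the lower bounds.}
Let $G_\Delta$ be $\mathcal N(\Delta,\sigma^2)$ in the Gaussian model and Bernoulli$(1/2+\Delta)$ in the bounded model. As $\Delta/\sigma\to0$, both $\KL(G_0\|G_\Delta)$ and $\kappa:=\KL(G_\Delta\|G_0)$ are asymptotic to $\Delta^2/(2\sigma^2)$. The variance of $\log(dG_\Delta/dG_0)$ under $G_\Delta$ is eventually at most $3\kappa$.

Under $P_0$, every treatment has distribution $G_0$. Under $P_k$, treatment $k$ has distribution $G_\Delta$ instead. Given a design, draw $\hat k$ from $\hat p$, and let $J$ be uniform on the treatments. Let $Q$ be the joint law of $J$ and the experiment when the experiment is run under $P_J$. Let $Q_0$ be their joint law when it is run under $P_0$, independently of $J$.

\begin{proof}[Proof of Theorem~\ref{thm:seq}]
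Differentiation shows that $(z-\ell)e^{-z^2/2}$ is maximized at $z_\ell$, which solves $z(z-\ell)=1$.

\emph{Lower bound.} Take $\Delta=zs$ for a fixed $z>0$, and put $\rho=Q(\hat k=J)$. We have $Q_0(\hat k=J)=1/K$. By (B3),
\[
\KL(Q_0\|Q)\le\frac nK\,\KL(G_0\|G_\Delta)=\frac{z^2}{2}+o(1).
\]
Data processing for the event $\{\hat k=J\}$ gives
\[
\KL(Q_0\|Q)\ge\Big(1-\frac1K\Big)\log\frac1{1-\rho}-H(1/K),
\]
where $H$ is the binary entropy. Therefore
\begin{equation}\label{eq:needle}
Q(\hat k\ne J)\ge e^{-z^2/2}-o(1).
\end{equation}
Let $\mu_0$ be the mean of $G_0$. Under $P_k$, the point mass at $k$ shows that $V(\mu)\ge\mu_0+\Delta-\lambda\log K$. Data processing also gives $\KL(p\|\pb)\ge p_k\log K-\log2$ for every $p$. Hence
\[
V(\mu)-W(p)\ge(\Delta-\lambda\log K)(1-p_k)-\lambda\log2.
\]
Average over $k$, take $z=z_\ell$, and use \eqref{eq:needle} and $\lambda=o(s)$. This gives $\liminf\Rseq/s\ge c(\ell)$.

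\emph{Upper bound.} Use the design of Section~\ref{sec:seqdesign}. We take $n$ and $K$ large throughout.

\emph{Step 1: the oracle value.} Let $v=\max_j\{\mu_{(j)}+\lambda\log(j/K)\}$. For $\lambda>0$ we have $e^{\mu_{(j)}/\lambda}\le e^{v/\lambda}K/j$. Summing over $j$ gives
\[
V(\mu)\le v+\lambda\log(1+\log K)=v+o(s).
\]
For $\lambda=0$, $V(\mu)=v$. Put $j_0=1$, $j_q=K$ and $v_i=\mu_{(j_i)}+\lambda\log(j_i/K)$. Every $j$ lies in some interval $[j_i,j_{i+1}]$, and $j_{i+1}\le2K^\delta j_i$. Therefore
\begin{equation}\label{eq:oracle}
V(\mu)\le\max_{0\le i<q}v_i+\delta\ell s+o(s).
\end{equation}

\emph{Step 2: the comparison stage.} Conditional on the candidates, each estimate in Stage~4 is unbiased and has variance at most $\sigma^2/\lfloor\delta^2n/2\rfloor$. There are $q+1$ candidates. So $\E W(\hat p)$ falls short of the expected largest welfare among them by $O(\sigma/\sqrt n)$, which is $o(s)$.

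\emph{Step 3: the maximum in \eqref{eq:oracle} is attained at some $i\ge1$.} Apply Lemma~\ref{lem:search}(ii) to the $i$th broad search, with $j=j_i$ and $m=m_i$. The two main loss terms are at most $\delta s/\{2(1-\delta^4)\}$ and $\delta s+o(s)$. Hence $\E[p^i\cdot\mu]\ge\mu_{(j_i)}-2\delta s$. The cap gives $\max_kp^i_k\le2/m_i\le4/(\delta^4j_i)$, so
\[
\KL(p^i\|\pb)\le\log(K/j_i)+\log(4/\delta^4).
\]
Thus $\E W(p^i)\ge v_i-2\delta s-o(s)$. By Steps 1 and 2, regret is at most $(2+\ell)\delta s+o(s)$.

\emph{Step 4: the maximum is attained at $i=0$.} Put $b=\lambda\log K$, so that $v_0=\mu^*-b$. The best candidate is at least as good as $p^{\mathcal S}$ when $k^*\in\mathcal S$, and at least as good as $p^0$ otherwise.

We have $|\mathcal S|\le\delta^3K$. Condition on Stage~1 and apply Lemma~\ref{lem:search}(ii) to the runoff with $j=m=1$. The two main loss terms are $\delta s/2$ and at most $\delta s+o(s)$. So, for nonempty $\mathcal S$,
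\begin{equation}\label{eq:runoff}
\E\Big[\max_{k\in\mathcal S}\mu_k-p^{\mathcal S}\cdot\mu\ \Big|\ \text{Stage 1}\Big]\le2\delta s.
\end{equation}
Every rule has penalty at most $b$. Hence $\E[\{v_0-W(p^{\mathcal S})\}\mathbf 1\{k^*\in\mathcal S\}]\le2\delta s$.

In Stage~1, $N'/n\to1-4\delta$ and $\max_kp_k^0\le h/N'=O(1/K)$. So the penalty of $p^0$ is $O(\lambda)=o(s)$. Put $\beta=2a/\sigma^2=z_\ell/s$. Lemma~\ref{lem:miss} gives
\begin{align*}
\E[\{v_0-W(p^0)\}\mathbf 1\{k^*\notin\mathcal S\}]
&\le\E[(X-b)_+\mathbf 1\{k^*\notin\mathcal S\}]+o(s)\\
&\le\sup_x\,(x-b)e^{-\beta(x-Ka/N')}+o(s)\\
&=\beta^{-1}\exp(-1-\beta b+\beta Ka/N')+o(s).
\end{align*}
Here $\beta b\to\ell z_\ell$ and $\beta Ka/N'\to z_\ell^2/\{2(1-4\delta)\}$. Also $1+\ell z_\ell=z_\ell^2$.

Steps 3 and 4 together give
\[
\limsup\frac{\Rseq}{s}\le\frac1{z_\ell}\exp\Big\{-z_\ell^2+\frac{z_\ell^2}{2(1-4\delta)}\Big\}+(2+\ell)\delta.
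\]
Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:waves}]
The penalty of every rule lies in $[0,\lambda\log K]$. It therefore changes regret by $O(s)=o(s\sqrt{L_r})$, and we may take $\lambda=0$.

\emph{Upper bounds.} We prove by induction on $r$ that $\limsup R^{(r)}/(s\sqrt{L_r})\le\sqrt{2/3}$ along every sequence satisfying Assumption~\ref{ass:limit}.

For large $n$, the event $\sum_kn_k>(1-\delta)n$ requires $K^{-1}\sum_k3U_k^2>1+\delta$. By Hoeffding's inequality this has probability at most $e^{-2K\delta^2/9}$. By (B1), the balanced trial with the empirical success rule has regret at most $\sigma\sqrt{2\log K/\lfloor n/K\rfloor}$. Since regret is nonnegative, replacing the design on this event adds at most $o(s)$.

For $r=1$ the claim now follows from Lemma~\ref{lem:screen}, on letting $\delta\to0$. For $r\ge2$, we have $m\to\infty$, $\delta n/m\to\infty$ and $m\le2K/L_{r-1}$. By the induction hypothesis, the remaining waves lose at most
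\[
O\Big(\sigma\sqrt{\frac{mL_{r-1}}{\delta n}}\Big)=O(s)
\]
relative to the best treatment kept. Lemma~\ref{lem:screen} again gives the claim. The second part of that lemma gives the upper bound for $R^{(r)}_{\mathrm{fix}}$ in the same way.

\emph{Lower bounds.} Fix $\delta\in(0,1/10]$. For $u\in[\delta,3]$, take
\[
\Delta=\Delta_u=s\sqrt{2(1-\delta)L_r/u}.
\]
By hypothesis $\Delta_u/\sigma\to0$, and so $\kappa n/K=(1-\delta+o(1))L_r/u$. Let $N_k^i$ be the number of subjects assigned to $k$ in wave $i$, and put $T=KN_J^1/n$. The law of $T$ does not depend on $u$, and $\E T\le1$. We claim that, uniformly in $u$,
\begin{equation}\label{eq:claim}
Q(\hat k=J,\ T\le u)\to0.
\end{equation}

Let $\Lambda_i$ be the sum of $\log(dG_\Delta/dG_0)$ over the outcomes of treatment $J$ in waves $1,\dots,i$. Then $e^{\Lambda_i}$ is the density of $Q$ with respect to $Q_0$ for $J$, the external randomization and the first $i$ waves. Define
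\[
b_1=(1-\delta/2)L_r,\qquad b_i=L_{r-i+1}/2\quad(2\le i\le r),
\]
and let $A_i=\{T\le u,\ \Lambda_1\le b_1,\dots,\Lambda_i\le b_i\}$.

Condition on $J$ and the first-wave allocation. If $T\le u$, then under $Q$ the variable $\Lambda_1$ has mean at most $(1-\delta+o(1))L_r$ and variance $O(L_r)$. Chebyshev's inequality gives $Q(T\le u,\ \Lambda_1>b_1)\to0$.

Now let $2\le i\le r$. The count $N_J^i$ is determined before wave $i$. Under $Q_0$, $J$ is independent of the experiment. Hence
\[
\E_Q[N_J^i\mathbf 1_{A_{i-1}}]\le e^{b_{i-1}}\E_{Q_0}N_J^i\le e^{b_{i-1}}n/K.
\]
Given $J$ and the history before wave $i$, the variable $(\Lambda_i-\Lambda_{i-1})_+$ has $Q$-mean at most $\kappa N_J^i+\sqrt{3\kappa N_J^i}\le2\kappa N_J^i+1$. Markov's inequality gives
\[
Q(A_{i-1}\setminus A_i)\le\frac{2\kappa(n/K)e^{b_{i-1}}+1}{b_i-b_{i-1}}.
\]
Write $L=L_{r-i+1}$. Then $b_i=L/2$, $b_{i-1}\le(1-\delta/2)\log L$, and $\kappa n/K=O(L_r)=O(\log L)$. The bound is thus $O(L^{-\delta/2}\log L)$, which tends to zero.

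Finally, $b_r\le(1-\delta/2)\log K$, so
\[
Q(\hat k=J,\ A_r)\le e^{b_r}Q_0(\hat k=J)\le K^{-\delta/2}.
\]
This proves \eqref{eq:claim}.

By \eqref{eq:claim}, regret under $Q$ is at least $\Delta_u\{\Prb(T\le u)-o(1)\}$. Give $u$ the prior density proportional to $\sqrt u$ on $[\delta,3]$. The normalizing constant is at most $2\sqrt3$, and
\[
\int_\delta^3\Prb(T\le u)\,du\ge\E(3-T)_+-\delta\ge2-\delta.
\]
The average regret of every $r$-wave design is therefore at least
\[
s\sqrt{2(1-\delta)L_r}\ \frac{2-\delta-o(1)}{2\sqrt3}.
\]
Letting $\delta\to0$ gives the lower bound for $R^{(r)}$.

Suppose now that the first wave is fixed. Let $\mathcal G=\{k:\E N_k^1\le(1+\delta)n/K\}$, so that $|\mathcal G|\ge\delta K/(1+\delta)$. Take $u=1+2\delta$. Each $N_k^1$ is constant or binomial, so Chebyshev's inequality gives $\Prb(N_k^1>un/K)\to0$ uniformly in $k\in\mathcal G$. By \eqref{eq:claim},
\[
\frac1{|\mathcal G|}\sum_{k\in\mathcal G}P_k(\hat k=k)\le\frac K{|\mathcal G|}\,Q(\hat k=J,\ T\le u)+o(1)\to0.
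\]
Worst-case regret is thus at least $(1-o(1))\Delta_{1+2\delta}$. Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Since $\Rseq\le R^{(1)}_{\mathrm{fix}}$, we bound the second from above and the first from below.

\emph{Upper bound.} Give each treatment $\lfloor n/K\rfloor$ subjects. The variables $f_k=(\bar Y_k-\mu_k)/\lambda$ are independent and centered. They satisfy \eqref{eq:subg} with $\sigma$ replaced by a number $\nu\sim s/\lambda\to0$. Let $p^*$ maximize $W$, and put $\psi(t)=\log\sum_kp_k^*e^{tf_k}$. Then
\[
V(\mu)-W(\hat p)=\lambda\,\KL(\hat p\|p^*)=\lambda\{\psi'(1)-\psi(1)\}=\lambda\int_0^1t\,\psi''(t)\,dt.
\]
The variance $\psi''(t)$ is at most the corresponding second moment. Jensen's inequality gives $e^{-\psi(t)}\le\sum_jp_j^*e^{-tf_j}$. Hence
\[
\psi''(t)\le\sum_{k,j}p_k^*p_j^*f_k^2e^{t(f_k-f_j)}.
\]
For $g=t(f_k-f_j)$ we have $\E(e^g-1)^2\le e^{4\nu^2}-1$. By Cauchy--Schwarz and (B1),
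\[
\E[f_k^2e^g]\le\nu^2+4\nu^2(e^{4\nu^2}-1)^{1/2}.
\]
Regret is therefore at most $(1+o(1))\lambda\nu^2/2$.

\emph{Lower bound.} Choose $\tau$ with $s/\tau\to0$ and $\tau/\min(\lambda,\sigma)\to0$. Let $F_k=G_{\tau\eta_k}$. The $\eta_k$ are independent draws from a fixed smooth density on $[-1,1]$ that vanishes at the endpoints and has Fisher information $I_0<\infty$. Let $\bar\mu$ be the posterior mean of $\mu$. Since $W$ is affine in $\mu$, average regret is at least $\E[V(\mu)-V(\bar\mu)]$.

The Hessian of $V$ has quadratic form $x\mapsto\Var_p(x)/\lambda$, where $p$ is the optimal rule at the point of evaluation. On the support of the prior, $p_k\ge e^{-2\tau/\lambda}/K$. Expand $V$ around $\bar\mu$. The linear term has mean zero, so
\[
\E[V(\mu)-V(\bar\mu)]\ge\frac{e^{-2\tau/\lambda}}{2\lambda}\,\E\Var_{\pb}(\mu-\bar\mu)
=\frac{e^{-2\tau/\lambda}}{2\lambda}\Big(1-\frac1K\Big)\frac1K\sum_k\E(\mu_k-\bar\mu_k)^2.
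\]
The equality holds because the likelihood of any sequential design factors over treatments, which makes the $\mu_k$ independent given the data.

One outcome has Fisher information at most $I=(1+o(1))/\sigma^2$ about its mean. Let $N_k$ be the number of subjects assigned to $k$. By (B3), (B4) and Jensen's inequality,
\[
\frac1K\sum_k\E(\mu_k-\bar\mu_k)^2\ge\frac1K\sum_k\frac1{I\,\E N_k+I_0/\tau^2}\ge\frac1{In/K+I_0/\tau^2}\sim s^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
For the lower bound, apply \eqref{eq:needle} with $z'>z$ and let $z'\downarrow z$.

For the upper bound, take $\delta=1/q$ with $q\ge10$ and $3\sqrt\delta<z$. Run Stage~1 of Section~\ref{sec:seqdesign} with $z$ in place of $z_\ell$. Add $q$ independent draws from $p^0$ to $\mathcal S$, run Stage~2 on the enlarged set, and draw $\hat k$ from the resulting rule.

In the notation of Lemma~\ref{lem:miss}, $\Prb(\Xi>\sqrt\delta s)\to0$ and
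\[
\Prb\{k^*\notin\mathcal S,\ X>(z-3\sqrt\delta)s\}\le\exp\Big\{-z(z-3\sqrt\delta)+\frac{z^2}{2(1-4\delta)}\Big\}+o(1).
\]
Outside these two events, either $k^*\in\mathcal S$ or $\mu^*-p^0\cdot\mu\le(z-2\sqrt\delta)s$. In the second case, Markov's inequality shows that each draw from $p^0$ is within $(z-\sqrt\delta)s$ of $\mu^*$ with probability at least $\sqrt\delta/z$. All $q$ draws fail with probability at most $\exp\{-1/(z\sqrt\delta)\}$.

The enlarged set has at most $\delta^3K+q$ members, so \eqref{eq:runoff} still holds for large $K$. By Markov's inequality, $\mu_{\hat k}$ falls more than $\sqrt\delta s$ below the best mean in that set with probability at most $2\sqrt\delta$. If none of these failures occurs, then $\mu^*-\mu_{\hat k}\le zs$. Add the probabilities and let $\delta\to0$.
\end{proof}

\section{Auxiliary results}\label{app:aux}

We use the following standard facts.

\begin{enumerate}
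\item[(B1)] A centered variable $\xi$ satisfying \eqref{eq:subg} has $\E\xi^2\le\sigma^2$, $\E\xi^4\le16\sigma^4$, and $\Prb(\xi>y)\le e^{-y^2/(2\sigma^2)}$ for $y\ge0$. The maximum of $K$ such variables has mean at most $\sigma\sqrt{2\log K}$. The average of $t$ independent copies satisfies \eqref{eq:subg} with $\sigma^2/t$ in place of $\sigma^2$.

\item[(B2)] \emph{Ville's inequality.} A nonnegative supermartingale that starts at one ever reaches the level $c>0$ with probability at most $1/c$.

\item[(B3)] Suppose a sequential design assigns $N_k$ subjects to treatment $k$. The divergence between the laws of the experiment under $(F_k)$ and $(F'_k)$ is $\sum_k\E_F[N_k]\,\KL(F_k\|F_k')$; see Garivier, M\'enard, and Stoltz (2019). In the Gaussian and Bernoulli families, the score for $\mu_k$ is a sum of martingale differences. Its variance is $\E N_k$ times the Fisher information of one outcome.

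\item[(B4)] \emph{The van Trees inequality} (Gill and Levit, 1995). Let a scalar parameter of a regular model have Fisher information $I(\cdot)$. Let its prior have an absolutely continuous density on a compact interval, vanishing at the endpoints, with Fisher information $I_{\mathrm{prior}}$. Then every estimator has Bayes mean squared error at least $1/(\E I+I_{\mathrm{prior}})$.
\end{enumerate}

\end{document}
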